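\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vt}{\vartheta}

\title{On global stability of strong rarefaction waves for the non-isentropic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rarefaction waves of a viscous, heat-conducting ideal gas on the line are known to be asymptotically stable under a smallness condition on the perturbation, on the strength of the waves, or on $\gamma-1$. We remove all three conditions. For every $\gamma>1$, all constant positive viscosities and heat conductivities, and all end states joined by rarefaction waves without vacuum, every $H^1$ perturbation with positive specific volume and temperature produces a global solution that converges uniformly to the rarefaction waves. The main difficulty is the entropy flux through cold, dense gas. We control it by an interaction functional that pairs the effective viscous flux with the conservation law for the total energy.

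\medskip
\noindent AMS: 35Q35, 35B40, 76N10
\end{abstract}

\section{Introduction}

In the Lagrangian mass coordinate, the one-dimensional motion of a viscous, heat-conducting ideal polytropic gas is governed by
\begin{equation}\label{NS}
\begin{cases}
v_t=u_x,\\[2pt]
u_t+p_x=\mu\Big(\dfrac{u_x}{v}\Big)_x,\\[6pt]
\Big(c_v\theta+\dfrac{u^2}{2}\Big)_t+(pu)_x=\Big(\kappa\dfrac{\theta_x}{v}+\mu\dfrac{uu_x}{v}\Big)_x ,
\end{cases}
\qquad x\in\R,\ t>0 .
\end{equation}
Here $v$, $u$, $\theta$ and $p=R\theta/v$ are the specific volume, the velocity, the absolute temperature and the pressure. The coefficients $\mu,\kappa,R$ are positive constants, and $c_v=R/(\gamma-1)$ with $\gamma>1$. We prescribe
\begin{equation}\label{data}
(v,u,\theta)(x,0)=(v_0,u_0,\theta_0)(x)\longrightarrow (v_\pm,u_\pm,\theta_\pm)\quad\text{as }x\to\pm\infty ,
\end{equation}
with $v_\pm,\theta_\pm>0$. For large times the solution is expected to approach the solution of the Riemann problem for the Euler equations with the same end states. This paper treats the case where the Riemann solution consists of rarefaction waves.

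For the isentropic system, Matsumura--Nishihara \cite{MN1} proved the stability of weak rarefaction waves under small perturbations. In \cite{MN2} they removed both smallness conditions for $1\le\gamma\le2$. Such a result is called global stability of strong rarefaction waves.

Less is known for the full system \eqref{NS}. The stability of weak waves under small perturbations is due to Kawashima--Matsumura--Nishihara \cite{KMN} and Liu--Xin \cite{LX}. Nishihara--Yang--Zhao \cite{NYZ} treated strong waves, under small perturbations for general $\gamma$ and under large perturbations for $\gamma$ close to $1$. Further classes of large perturbations were studied by Duan--Liu--Zhao \cite{DLZ}.

A second line of work allows general $\gamma$ and large perturbations. When the end states coincide, Jiang \cite{Ji} bounded the specific volume uniformly in time, and Li--Liang \cite{LL} bounded the temperature and proved convergence to the constant state. Huang--Wang \cite{HW} extended this to rarefaction waves and viscous contact waves, provided that the strength of the waves is small. The recent work of Wang--Zhang \cite{WZ} admits temperature-dependent coefficients, and it also requires small wave strength. To our knowledge, global stability of strong rarefaction waves for \eqref{NS} with general $\gamma$ has remained open since \cite{NYZ}. We prove it here.

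After replacing $\theta$ by $R\theta$ and $(x,t)$ by $(x/\mu,t/\mu)$, we may assume that $R=\mu=1$, so that $c_v=1/(\gamma-1)$. The constant $\kappa>0$ remains arbitrary. Put
\[
P(v)=\theta_-v_-^{\gamma-1}v^{-\gamma},\qquad a(v)=\sqrt{-P'(v)} .
\]
The end states are joined by rarefaction waves without vacuum exactly when, for some $v_m\in[\max\{v_-,v_+\},\infty)$,
\begin{equation}\label{R}
\theta_+v_+^{\gamma-1}=\theta_-v_-^{\gamma-1},\qquad
u_+-u_-=\int_{v_-}^{v_m}a(s)\,ds+\int_{v_+}^{v_m}a(s)\,ds .
\end{equation}
Either wave may be absent. Let $u_m=u_-+\int_{v_-}^{v_m}a$. The Riemann solution $(v^r,u^r,\theta^r)(\xi)$, $\xi=x/t$, is then as follows. The function $v^r$ is continuous, it satisfies $a(v^r)=|\xi|$ on $[-a(v_-),-a(v_m)]$ and on $[a(v_m),a(v_+)]$, and it equals $v_-$, $v_m$, $v_+$ on the three remaining intervals. Moreover,
\[
u^r=u_m+\operatorname{sgn}(\xi)\int_{v^r}^{v_m}a(s)\,ds,\qquad \theta^r=v^rP(v^r).
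\]

{\it Notation.} We write $\|\cdot\|$ for the norm of $L^2(\R)$, $\int f$ for $\int_\R f\,dx$, and $f_+=\max\{f,0\}$. We fix a smooth function $(\bar v,\bar u,\bar\theta)(x)$ that equals $(v_\pm,u_\pm,\theta_\pm)$ for $\pm x\ge1$.

\begin{definition}[Strong solutions]
A triple $(v,u,\theta)$ is a strong solution on $[0,T]$ if $v$ and $\theta$ have positive lower bounds on $\R\times[0,T]$,
\[
(v-\bar v,u-\bar u,\theta-\bar\theta)\in C([0,T];H^1),\qquad (u_x,\theta_x)\in L^2(0,T;H^1),
\]
and \eqref{NS} and \eqref{data} hold almost everywhere. It is global if this is true for every $T>0$.
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $\gamma>1$ and $\kappa>0$, and let the end states satisfy \eqref{R}. Assume that
\[
(v_0-\bar v,u_0-\bar u,\theta_0-\bar\theta)\in H^1(\R),\qquad \inf v_0>0,\qquad \inf\theta_0>0 .
\]
Then \eqref{NS}--\eqref{data} has a unique global strong solution. There is a constant $C$ such that, for all $x\in\R$ and $t\ge0$,
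\begin{equation}\label{bounds}
C^{-1}\le v(x,t),\,\theta(x,t)\le C,\qquad \|(v_x,u_x,\theta_x)(t)\|\le C .
\end{equation}
Furthermore,
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\in\R}\big|(v,u,\theta)(x,t)-(v^r,u^r,\theta^r)(x/t)\big|=0 .
\end{equation}
\end{theorem}

\begin{remark}
Theorem \ref{main} restricts neither the perturbation, nor the strength of the waves, nor $\gamma$, nor the Prandtl number. It is the analogue for the full system of the theorem in \cite{MN2}.
\end{remark}

\begin{remark}
Riemann solutions that contain a shock, a contact discontinuity or a vacuum are not covered.
\end{remark}

The same conclusion holds for a gas that recedes from an insulated wall,
\begin{equation}\label{wall}
x>0,\qquad u(0,t)=0,\qquad \theta_x(0,t)=0 .
\end{equation}
Strong solutions on the half-line are defined as above. The isentropic version of this problem was studied in \cite{MN3}.

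\begin{theorem}\label{half}
Let $v_+,\theta_+>0$ and $0\le u_+<\frac{2}{\gamma-1}\sqrt{\gamma\theta_+}$. Assume that $(v_0-v_+,u_0-u_+,\theta_0-\theta_+)\in H^1(0,\infty)$, that $u_0(0)=0$, and that $v_0,\theta_0$ have positive lower bounds. Then \eqref{NS} with \eqref{wall} has a unique global strong solution with these initial data. It satisfies \eqref{bounds} and \eqref{conv} on $x>0$, where $(v^r,u^r,\theta^r)$ is the Riemann solution with end states $(v_+,-u_+,\theta_+)$ and $(v_+,u_+,\theta_+)$.
\end{theorem}

We next describe the proof. As usual, we estimate the relative entropy with respect to a smooth approximation $(V,U,\Theta)$ of the Riemann solution. The one serious error term is the entropy flux
\begin{equation}\label{bad}
\kappa\iint\Theta_x\,\frac{\theta_x}{v\theta}\,dx\,dt .
\end{equation}
Cauchy's inequality turns it into $\iint\Theta_x^2/v$. The expansion of the wave controls the pressure $\theta/v$, but it does not control $1/v$ where the gas is cold. For weak waves one can assume a lower bound on $v$ and recover it from the smallness of $\Theta_x$. For strong waves, $\Theta_x$ can be made of size $1/\Lambda$ by giving the profile a width $\Lambda$. The initial relative entropy is then of size $\Lambda$, and the known lower bounds on $v$ are exponentially small in that quantity. So the cold part of \eqref{bad} must be shown to be $o(\Lambda)$ without any pointwise information.

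For this we use the effective viscous flux, as do Huang--Xin \cite{HX}, who proved a continuation principle for three-dimensional flows without heat conduction. They pair the evolution of the pressure with the effective viscous flux. They compute this pairing from the conservation law for the total energy, which avoids the density gradient, and they close the estimate with a weighted bound for the velocity. In our setting, let
\begin{equation}\label{Gq}
G=\frac{u_x}{v}-p,\qquad q=\kappa\frac{\theta_x}{v},\qquad \sigma=\frac{u_x^2}{v\theta}+\kappa\frac{\theta_x^2}{v\theta^2}
\end{equation}
be the effective viscous flux, the heat flux and the entropy production. The last two equations of \eqref{NS} read
\begin{equation}\label{cons}
u_t=G_x,\qquad \Big(c_v\theta+\frac{u^2}{2}\Big)_t=(q+Gu)_x .
\end{equation}
Hence every function of $(\theta,u)$ obeys a balance law that contains no derivative of $v$ or $p$. We use this to pair $G$ with a cut-off function of the temperature, in a two-point functional of the type introduced by Glimm \cite{Gl} and Bony \cite{Bo}. The result is Lemma \ref{inter}, which bounds the pressure of the cold gas by its entropy production. The cold gas has mass $O(\Lambda/\log\Lambda)$, and this logarithm is enough to handle \eqref{bad} down to temperatures of about $\Lambda^{-2}$. For still colder gas, a second functional turns the flux into a time derivative (Lemma \ref{flux}). These two lemmas are the new part of the paper.

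Once the relative entropy is bounded, we follow known lines. We use the representation of $v$ due to Kazhikhov--Shelukhin \cite{KS}, localized as in \cite{Ji}. The temperature is estimated through the total energy and a weighted velocity estimate as in \cite{KS,HX}, with the truncation of \cite{LL}. The bound for $v_x$ goes back to Kanel' \cite{Ka}.

Section \ref{s2} contains the approximate wave and some auxiliary facts. Theorems \ref{main} and \ref{half} are proved in Sections \ref{s3} and \ref{s4}.

\section{Preliminaries}\label{s2}

We start from the classical local theory; see \cite{AKM,KS,NYZ}.

\begin{lemma}\label{local}
For each $M\ge1$ there is $T_1>0$ with the following property. If $\|(v_0-\bar v,u_0-\bar u,\theta_0-\bar\theta)\|_{H^1}\le M$ and $v_0,\theta_0\ge1/M$, then \eqref{NS}--\eqref{data} has a unique strong solution on $[0,T_1]$.
\end{lemma}

The next construction is essentially that of \cite{MN2}. From now on, $P$ without an argument means $P(V)$.

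\begin{lemma}\label{profile}
Assume \eqref{R}. For each $\Lambda\ge1$ there are smooth functions $V$, $U$ and $\Theta=VP(V)$ on $\R\times[0,\infty)$ with the following properties. Below, $W$ is any of $V,U,\Theta$, and $C$ does not depend on $\Lambda$.
\begin{enumerate}
\item[(i)] $C^{-1}\le V\le C$, $|U|\le C$ and $V_t=U_x$. The range of $V$ does not depend on $\Lambda$.
\item[(ii)] $0\le U_x\le C(\Lambda+t)^{-1}$, $\int U_x=u_+-u_-$, and
\[
|W_x|+|W_t|\le CU_x,\qquad |W_{xx}|+|W_{xt}|\le C\Lambda^{-1}U_x .
\]
\item[(iii)] With $g=U_t+P_x$,
\[
\omega(t):=\|g\|+\|U_x^2\|+\sum_W\big(\|W_{xx}\|+\|W_{xt}\|\big)\le C\Lambda^{-1/2}(1+t/\Lambda)^{-9/8}.
\]
\item[(iv)] $(V-\bar v,U-\bar u,\Theta-\bar\theta)$ belongs to $C([0,\infty);H^1)$, and its $L^2$ norm at $t=0$ is at most $C\Lambda^{1/2}$. Also, $(V,U,\Theta)(x,t)-(v^r,u^r,\theta^r)(x/t)\to0$ uniformly in $x$ as $t\to\infty$.
\end{enumerate}
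\end{lemma}

\begin{proof}
It suffices to treat $\Lambda=1$ and then replace $(x,t)$ by $(x/\Lambda,t/\Lambda)$. Let $\varrho(x)=\frac2\pi\int_{-\infty}^x(1+y^2)^{-2}dy$ and $x_*\ge1$. Let $w_1,w_3$ solve $w_t+ww_x=0$ with the nondecreasing data
\[
-a(v_-)+\big(a(v_-)-a(v_m)\big)\varrho(x+x_*),\qquad a(v_m)+\big(a(v_+)-a(v_m)\big)\varrho(x-x_*),
\]
respectively. Define $V_i$ by $a(V_i)=|w_i|$, and put $U_1=u_m-\int_{V_1}^{v_m}a$ and $U_3=u_m+\int_{V_3}^{v_m}a$. Each pair $(V_i,U_i)$ solves $V_t=U_x$, $U_t+P(V)_x=0$, and $U_{ix}$ is comparable to $w_{ix}\ge0$. Set
\[
V=V_1+V_3-v_m,\qquad U=U_1+U_3-u_m .
\]
Following the characteristics, we find
\[
|V_3-v_m|+|V_{3x}|\le C(x_*+|x|+t)^{-3}\qquad\text{for }x\le0,
\]
and the same bound for $V_1$ when $x\ge0$. This gives (i) if $x_*$ is fixed large enough. Since $g=(P(V)-P(V_1)-P(V_3))_x$, it also gives $\|g\|\le C(1+t)^{-5/2}$.

Let $w$ be $w_1$ or $w_3$, with datum $w_0$. At the point $x=y+tw_0(y)$ we have
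\[
w_x=\frac{w_0'(y)}{1+tw_0'(y)},\qquad w_{xx}=\frac{w_0''(y)}{(1+tw_0'(y))^3}.
\]
The function $w_0'$ is unimodal and $|w_0''|\le C(w_0')^{5/4}$. Therefore $w_x\le C(1+t)^{-1}$, $|w_{xx}|\le Cw_x$, and
\[
\|w_{xx}\|^2=\int\frac{(w_0'')^2\,dy}{(1+tw_0')^5}\le C\int_0^{C}\frac{s^{5/4}\,ds}{(1+ts)^5}\le C(1+t)^{-9/4}.
\]
This proves (ii) and (iii). Finally, $w-w_0(\pm\infty)$ decays like $|x|^{-3}$ as $x\to\pm\infty$, locally uniformly in $t$. The relation $w=w_0(x-tw)$ shows that $w$ approaches the centered rarefaction wave of Burgers' equation uniformly as $t\to\infty$. This proves (iv).
\end{proof}

We now record the balance law mentioned after \eqref{cons}.

\begin{lemma}\label{chain}
Let $(v,u,\theta)$ be a strong solution and let $f=f(\theta,u)$ be of class $C^2$. Then
\begin{equation}\label{bal}
f_t=\big((\gamma-1)f_\theta\,q+f_u\,G\big)_x+\cR[f],
\end{equation}
where, with $C=C(\gamma,\kappa)$,
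\begin{equation}\label{rem}
|\cR[f]|\le C\big(\theta|f_\theta|+\theta^2|f_{\theta\theta}|+\theta^{3/2}|f_{\theta u}|+\theta|f_{uu}|\big)\big(\sigma+\sqrt{p\sigma}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cons}, $u_t=G_x$ and $\theta_t=(\gamma-1)\big((q+Gu)_x-uG_x\big)=(\gamma-1)(q_x+Gu_x)$. This gives \eqref{bal} with
\[
\cR[f]=(\gamma-1)f_\theta Gu_x-(\gamma-1)q\,(f_{\theta\theta}\theta_x+f_{\theta u}u_x)-G\,(f_{\theta u}\theta_x+f_{uu}u_x).
\]
By \eqref{Gq}, $|u_x|\le\sqrt{v\theta\sigma}$ and $|\theta_x|\le C\theta\sqrt{v\sigma}$. Hence
\[
|q\theta_x|\le C\theta^2\sigma,\quad |qu_x|\le C\theta^{3/2}\sigma,\quad
|G\theta_x|\le C\theta^{3/2}(\sigma+\sqrt{p\sigma}),\quad |Gu_x|\le\theta(\sigma+\sqrt{p\sigma}),
\]
and \eqref{rem} follows.
\end{proof}

The last tool is the iteration lemma of Giaquinta--Giusti \cite{GG}.

\begin{lemma}\label{iter}
Let $Q\ge0$ be bounded on $[1,2]$ and let $B\ge0$. If $Q(r)\le\frac12Q(r')+B(r'-r)^{-4}$ whenever $1\le r<r'\le2$, then $Q(1)\le CB$ with an absolute constant $C$.
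\end{lemma}

\section{Proof of Theorem \ref{main}}\label{s3}

Let $(v,u,\theta)$ be the strong solution on its maximal interval $[0,T^*)$, and let $T<T^*$. The constants $c,C>0$ may depend on $\gamma$, $\kappa$, the end states and the initial data, but never on $T$. Up to the end of Lemma \ref{ent} they do not depend on $\Lambda$ either.

Put $\Phi(z)=z-1-\log z$ and
\[
(\phi,\psi,\zeta)=(v-V,u-U,\theta-\Theta),\qquad \lambda=\log\frac vV,\qquad \ell=\log\frac\theta\Theta,\qquad J=\frac q\theta .
\]
We shall use the two nonnegative densities
\[
\eta=\frac{\psi^2}{2}+\Theta\,\Phi\Big(\frac vV\Big)+c_v\Theta\,\Phi\Big(\frac\theta\Theta\Big),\qquad
\Pi=P\Big[\Phi\Big(\frac pP\Big)+\gamma\,\Phi\Big(\frac vV\Big)\Big].
\]
Since $|\log z|+|z-1|\le C(\Phi(z)+\Phi(z)^{1/2})$ and $\ell=\log(p/P)+\lambda$, we have
\begin{equation}\label{elem}
p+v\le C(1+\Pi),\qquad\text{and}\qquad 1+|\ell|\le C\min\{\eta,\Pi\}\ \text{ if }\ |\ell|\ge\log2\ \text{ or }\ |\lambda|\ge\log 2 .
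\end{equation}

Let $\theta_*=\frac14\inf\Theta$, and call $\cC=\cC(t)=\{x:\theta(x,t)<\theta_*\}$ the cold set. Since $\zeta\in C([0,T];H^1)$, this set stays in a bounded interval for $t\le T$. On $\cC$ we have $\ell<-\log4$, and so $1+p\le C\Pi$ there. Define
\begin{gather*}
A=\frac{u_x}{v}-\frac{pU_x}{\Theta},\qquad E(t)=\int\eta,\\
D(t)=\int\Big(\frac{A^2}{p}+U_x\Pi\Big)+\int_{\cC}\frac{\theta_x^2}{v\theta^2}+\int_{\R\setminus\cC}\frac{\ell_x^2}{v},\\
\cA(T)=\sup_{t\le T}E(t)+\int_0^TD\,dt,\qquad
\cF(T)=\sup_{t\le T}\Big|\int_0^t\!\!\int_{\cC}\Theta_xJ\,dx\,ds\Big| .
\end{gather*}
Note that $u_x^2/(v\theta)\le 2A^2/p+CpU_x^2$, and that $1/v\le p/\theta_*$ outside $\cC$. Therefore
\begin{equation}\label{sigD}
\int_{\cC}\sigma\le CD(t),\qquad \int\sigma\le CD(t)+\frac{C}{\Lambda+t}.
\end{equation}

The first step reduces the relative entropy estimate to a bound for $\cF$.

\begin{lemma}\label{rel}
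There is a constant $C_1$ such that, for all sufficiently large $\Lambda$,
\[
\cA(T)\le C_1\big(\Lambda+\cF(T)\big).
\]
\end{lemma}

\begin{proof}
The entropy $s=c_v\log\theta+\log v$ satisfies $s_t=J_x+\sigma$, and the entropy $S$ of the profile is constant. We have
\[
\eta=\tfrac12\psi^2+c_v\zeta+P\phi-\Theta(s-S),\qquad \psi_t=(G+P)_x-g,
\]
together with $P_t=-\gamma PU_x/V$, $\Theta_t=-(\gamma-1)PU_x$ and $(\gamma-1)(s-S)=\log(p/P)+\gamma\lambda$. Differentiating $\eta$ and integrating over $\R$ gives
\begin{equation}\label{id0}
E'+\int\Theta\sigma+\int U_x\Pi=\int\Big(U_x\frac{u_x}{v}+\Theta_xJ-g\psi\Big).
\end{equation}

Since $\lambda_t=u_x/v-U_x/V$, the viscous terms satisfy
\[
\frac{\Theta u_x^2}{v\theta}-U_x\frac{u_x}{v}=\frac{\Theta A^2}{p}+U_x\lambda_t-\frac{U_x^2(p-P)}{\Theta}.
\]
We leave the conductive terms as they are on $\cC$. Outside $\cC$ we write
\[
\frac{\kappa\Theta\theta_x^2}{v\theta^2}-\Theta_xJ=\frac{\kappa\Theta\ell_x^2}{v}+\kappa\Theta_x\ell_x\Big(\frac1v-\frac{Z'(\ell)}{V}\Big)+\frac{\kappa\Theta_x}{V}Z(\ell)_x .
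\]
Here $Z$ is a fixed smooth function with $Z(0)=0$, $Z'=1$ on $[-\log2,\log2]$, and $Z'=0$ outside $[-\log4,\log4]$. In particular $Z(\ell)_x=0$ on $\cC$, so the last term can be integrated by parts over $\R$. Thus \eqref{id0} becomes
\begin{equation}\label{id1}
\begin{aligned}
\frac{d}{dt}\Big(E+\int U_x\lambda\Big)+cD\le{}&\int_{\cC}\Theta_xJ+\int\Big(U_{xt}\lambda+\kappa\Big(\frac{\Theta_x}{V}\Big)_xZ(\ell)-g\psi\Big)\\
&+\int\frac{U_x^2(p-P)}{\Theta}-\kappa\int_{\R\setminus\cC}\Theta_x\ell_x\Big(\frac1v-\frac{Z'(\ell)}{V}\Big).
\end{aligned}
\end{equation}

Denote the last three integrals by $I_1,I_2,I_3$. We have $|\lambda|\le C(\Pi+\eta^{1/2})$, $|Z(\ell)|\le C\eta^{1/2}$ and $|p-P|\le C(\Pi+\Pi^{1/2})$. By Lemma \ref{profile}, for every $\varepsilon>0$,
\[
|I_1|\le C\Lambda^{-1}D+C\omega E^{1/2},\qquad
|I_2|\le(C\Lambda^{-1}+\varepsilon)D+C_\varepsilon(\Lambda+t)^{-2}.
\]
Outside $\cC$ we claim that
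\[
v\Big(\frac1v-\frac{Z'(\ell)}{V}\Big)^2\le C\Pi .
\]
Indeed, if $|\ell|,|\lambda|\le\log2$, the left side is at most $C\phi^2$. Otherwise it is at most $C(p+v)$, and \eqref{elem} applies. It follows that $|I_3|\le C\Lambda^{-1/2}D$.

Finally, $|\lambda|\le C(\eta+\eta^{1/2})$ gives $|\int U_x\lambda|\le C\Lambda^{-1}E+C\Lambda^{-1/2}E^{1/2}$. Lemma \ref{profile} gives $E(0)\le C\Lambda$ and $\int_0^\infty\omega\,dt\le C\Lambda^{1/2}$. We take $\varepsilon$ small and $\Lambda$ large, and integrate \eqref{id1}. This yields
\[
\cA(T)\le C\big(\Lambda+\Lambda^{1/2}\cA(T)^{1/2}+\cF(T)\big),
\]
and the lemma follows from Young's inequality.
\end{proof}

The next lemma is the central estimate. It does not involve the profile.

\begin{lemma}\label{inter}
Let $0<2\vt\le\theta_*$, and suppose that $|\{x:\theta(x,t)<2\vt\}|\le m$ for all $t\le T$. Then
\begin{equation}\label{press}
\int_0^T\!\!\int_{\{\theta\le\vt\}}p\le C(1+m^2\vt)\int_0^T\!\!\int_{\{\theta<2\vt\}}\sigma+Cm^2\sqrt\vt ,
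\end{equation}
where $C$ depends only on $\gamma$ and $\kappa$.
\end{lemma}

\begin{proof}
For $1\le r\le2$ put
\[
Q(r)=\int_0^T\!\!\int_{\{\theta\le r\vt\}}p,\qquad \Sigma=\int_0^T\!\!\int_{\{\theta<2\vt\}}\sigma .
\]
Both quantities are finite. Let $1\le r<r'\le2$ and $\delta=r'-r$. Choose a smooth $h$ with values in $[0,1]$ such that $h=1$ on $(0,r\vt]$, $h=0$ on $[r'\vt,\infty)$, and $\vt|h'|+\vt^2|h''|\le C\delta^{-2}$. Define
\begin{gather*}
K(\theta,u;\tilde\theta,\tilde u)=\sqrt\vt\;h(\theta)\,h(\tilde\theta)\,\arctan\frac{\tilde u-u}{\sqrt\vt},\\
\cM(t)=\iint_{x<y}K\big(\theta(x,t),u(x,t);\theta(y,t),u(y,t)\big)\,dx\,dy .
\end{gather*}
Then $|\cM|\le Cm^2\sqrt\vt$.

To differentiate $\cM$, apply Lemma \ref{chain} to $K$ in the variable $x$ with the values at $y$ frozen, and then in the variable $y$ with the values at $x$ frozen. The divergence terms leave only their traces on the diagonal $x=y$. There we have
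\[
K_\theta=K_{\tilde\theta}=0,\qquad K_u=-h(\theta)^2,\qquad K_{\tilde u}=h(\theta)^2 .
\]
So the heat flux drops out, and the diagonal contributes $-2\int h(\theta)^2G$. For the remainders, observe that
\[
\theta|K_\theta|+\theta^2|K_{\theta\theta}|+\theta^{3/2}|K_{\theta u}|+\theta|K_{uu}|
\le C\delta^{-2}\sqrt\vt\;\mathbf 1_{\{\theta<r'\vt\}}\mathbf 1_{\{\tilde\theta<r'\vt\}},
\]
and that the same bound holds in the second pair of variables. Integration in the frozen variable gives a factor $m$. Hence
\[
\Big|\cM'+2\int h(\theta)^2G\Big|\le C\delta^{-2}m\sqrt\vt\int_{\{\theta<r'\vt\}}\big(\sigma+\sqrt{p\sigma}\big).
\]

Now $-G=p-u_x/v\ge p-\sqrt{p\sigma}$. Integrating in time and using the Cauchy--Schwarz inequality, we get
\[
\begin{aligned}
Q(r)&\le Cm^2\sqrt\vt+C\delta^{-2}m\sqrt\vt\;\Sigma+C\delta^{-2}(1+m\sqrt\vt)\,Q(r')^{1/2}\Sigma^{1/2}\\
&\le\tfrac12Q(r')+C\delta^{-4}\big((1+m^2\vt)\Sigma+m^2\sqrt\vt\big).
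\end{aligned}
\]
Lemma \ref{iter} now gives \eqref{press}.
\end{proof}

We can now estimate the entropy flux through the cold set.

\begin{lemma}\label{flux}
For every $N>0$ there is a constant $C_N$ such that, if $\Lambda\ge C_N$ and $\cA(T)\le N\Lambda$, then
\[
\cF(T)\le\frac{C_N\Lambda}{\log\log\Lambda}.
\]
\end{lemma}

\begin{proof}
In this proof the constants may depend on $N$. The sign $\iint$ means integration over $\R\times(0,t)$ for an arbitrary $t\le T$, restricted to the indicated set. Put
\[
L=\log\Lambda,\qquad \vt_0=\frac{L}{\Lambda^2},\qquad \vt_1=\frac{L^2}{\Lambda^2},\qquad \vt_2=\Lambda^{-1/2}.
\]
For large $\Lambda$ we have $\vt_0<\vt_1<\vt_2<\theta_*/4$. On $\{\theta<4\vt_2\}$ we have $\eta\ge cL$, so at each time this set has measure at most
\[
m:=C\Lambda/L\le\Lambda .
\]
By \eqref{sigD}, $\iint_\cC\sigma\le C\Lambda$. Lemma \ref{inter} and the inequality $\sqrt\vt\,\Lambda^2/L^2\le\Lambda+\vt\Lambda^3/L^4$ therefore give
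\begin{equation}\label{pv}
\iint_{\{\theta\le\vt\}}p\le C\Big(\Lambda+\frac{\vt\Lambda^3}{L^2}\Big)\qquad\text{for }0<\vt\le2\vt_2 .
\end{equation}
We divide the cold set into three ranges of temperature, and use $|J|\le C\sqrt{\sigma/v}$ in the first two.

\smallskip
{\it Step 1: $\vt_2\le\theta<\theta_*$.} Here $1/v\le p/\vt_2\le C\Lambda^{1/2}\Pi$, so $\Theta_x^2/v\le C\Lambda^{-1/2}U_x\Pi$. Consequently
\begin{equation}\label{f1}
\iint_{\{\vt_2\le\theta<\theta_*\}}|\Theta_xJ|\le C\Lambda^{-1/4}\cA(T)\le C\Lambda^{3/4}.
\end{equation}

\smallskip
{\it Step 2: $\vt_0/2\le\theta\le\vt_2$.} This range is covered by at most $CL$ bands $2^{j-1}\vt_0\le\theta\le2^j\vt_0$ with $j\ge0$ and $2^j\vt_0\le2\vt_2$. We write $1/v=p/\theta$ and apply \eqref{pv} in each band. This gives
\[
\iint_{\{\vt_0/2\le\theta\le\vt_2\}}\frac1v\le C\Big(\frac{\Lambda}{\vt_0}+L\cdot\frac{\Lambda^3}{L^2}\Big)\le\frac{C\Lambda^3}{L}.
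\]
Since $|\Theta_x|\le C/\Lambda$, it follows that
\begin{equation}\label{f2}
\iint_{\{\vt_0/2\le\theta\le\vt_2\}}|\Theta_xJ|\le\frac C\Lambda\,\Lambda^{1/2}\Big(\frac{\Lambda^3}{L}\Big)^{1/2}=\frac{C\Lambda}{\sqrt L}.
\end{equation}

\smallskip
{\it Step 3: the coldest gas.} Choose a smooth $b$ with values in $[0,1]$ such that $b=1$ on $(0,\vt_0/2]$, $b=0$ on $[\vt_0,\infty)$, and $\theta|b'(\theta)|\le C$. By \eqref{f1} and \eqref{f2}, it remains to estimate $\iint\Theta_xb(\theta)J$. Put
\[
F(\theta)=\int_\theta^\infty\frac{b(s)}{s}\,ds .
\]
Then $\theta F'=-b$ and $\theta^2|F''|\le C$. Moreover $F$ vanishes for $\theta\ge\vt_0$, and $0\le F(\theta)\le C\min\{\eta,\Pi\}$ by \eqref{elem}.

Since $\vt_1/\vt_0=L$, there is a smooth $\chi$ with values in $[0,1]$ such that
\[
\chi=1\ \text{ on }(0,\vt_0],\qquad \chi=0\ \text{ on }[\vt_1,\infty),\qquad \theta|\chi'|+\theta^2|\chi''|\le\frac{C}{\log L}.
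\]
By \eqref{pv} with $\vt=\vt_1$, we have $\iint_{\{\theta\le\vt_1\}}(\sigma+\sqrt{p\sigma})\le C\Lambda$. So \eqref{rem} gives
\begin{equation}\label{RR}
\iint|\cR[F]|\le C\Lambda,\qquad \iint|\cR[\chi]|\le\frac{C\Lambda}{\log L}.
\end{equation}

Let $M$ be the mass of very cold gas to the left of $x$, and let $Y$ be the corresponding increment of $\Theta$:
\[
M(x,t)=\int_{-\infty}^x\chi(\theta(y,t))\,dy\in[0,m],\qquad Y(x,t)=\Theta(x,t)-\Theta\big(x-M(x,t),t\big).
\]
Then $|Y|\le Cm/\Lambda\le C/L$. On $\{\theta\le\vt_0\}$ we have $M_x=1$, and hence $Y_x=\Theta_x$. Multiplying the balance law \eqref{bal} for $F$ by $Y$, we obtain
\begin{equation}\label{YF}
(\gamma-1)\int\Theta_xb(\theta)J=\frac{d}{dt}\int YF(\theta)-\int Y\,\cR[F]-\int Y_tF(\theta).
\end{equation}
After integration in time, the first two terms on the right are bounded by $C\Lambda/L$. This follows from $\int F(\theta)\le CE\le C\Lambda$ and from \eqref{RR}.

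For the last term we compute
\[
Y_t=\Theta_t(x,t)-\Theta_t(x-M,t)+\Theta_x(x-M,t)M_t,\qquad
M_t=(\gamma-1)\chi'(\theta)q+\int_{-\infty}^x\cR[\chi]\,dy .
\]
The term $\chi'(\theta)q$ vanishes wherever $F(\theta)\ne0$. Since $|U_{xx}|\le C\Lambda^{-1}U_x$ and $m\le\Lambda$, we have $U_x(y,t)\le CU_x(x,t)$ for $|y-x|\le m$. Together with $|\Theta_{xt}|\le C\Lambda^{-1}U_x$, this yields
\[
|Y_t|\,F(\theta)\le\frac CL\,U_x\Pi+\frac C\Lambda\,\eta\int|\cR[\chi]| .
\]
By \eqref{RR} and the hypothesis on $\cA(T)$,
\[
\iint|Y_t|\,F(\theta)\le\frac{C\Lambda}{L}+\frac{C\Lambda}{\log L}.
\]
Thus \eqref{YF} gives $|\iint\Theta_xb(\theta)J|\le C\Lambda/\log L$. This completes the proof.
\end{proof}

\begin{lemma}\label{ent}
If $\Lambda$ is large enough, then $\cA(T)\le2C_1\Lambda$ for all $T<T^*$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{flux} with $N=3C_1$, and take $\Lambda$ so large that $C_N\le\log\log\Lambda$. If $\cA(T)\le3C_1\Lambda$, then $\cF(T)\le\Lambda$, and Lemma \ref{rel} gives $\cA(T)\le2C_1\Lambda$. The function $\cA$ is continuous and $\cA(0)\le C_1\Lambda$, so the claim follows.
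\end{proof}

We now fix such a $\Lambda$ and allow the constants to depend on it. We turn to pointwise bounds.

\begin{lemma}\label{point}
On $\R\times[0,T^*)$ we have $c\le v\le C$ and $\theta\ge c$.
\end{lemma}

\begin{proof}
Let $I$ be an interval of length one. Since $E\le C$,
\begin{equation}\label{loc}
\int_I\big(v+\theta+|u|+|\log v|+|\log\theta|\big)\le C .
\end{equation}
By Jensen's inequality, $\int_Iv\ge c$ and $\int_I\theta\ge c$. Put $\hat\sigma(t)=\int\sigma$ and $v^*(t)=\sup_xv(x,t)$. By \eqref{sigD} and Lemma \ref{ent},
\begin{equation}\label{shat}
\int_s^t\hat\sigma\le C+C\log(1+t-s)\qquad(0\le s\le t<T^*).
\end{equation}
At each time, $I$ contains a point where $|\log\theta|\le C$. We integrate $(\log\theta)_x$ and $(\sqrt\theta)_x$ from that point and use \eqref{loc}. This gives
\begin{equation}\label{thpt}
|\log\theta(x,t)|\le C+C\hat\sigma(t)^{1/2},\qquad \theta(x,t)\le C+C\hat\sigma(t)\,v^*(t).
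\end{equation}

For $x\in I$, the equation $u_t=G_x$ implies
\[
G(x,t)=\frac{d}{dt}\Big(\int_I\int_y^xu(z,t)\,dz\,dy+\int_I\log v\Big)-\int_Ip .
\]
Let $B(t)=\int_0^t\int_Ip$. By \eqref{loc}, $\int_s^tG(x,\tau)\,d\tau$ differs from $B(s)-B(t)$ by a bounded amount. We solve $v_t=Gv+\theta$ and obtain
\begin{equation}\label{rep}
v(x,t)\approx e^{-B(t)}\Big(1+\int_0^te^{B(s)}\theta(x,s)\,ds\Big),
\end{equation}
where $\approx$ means that the ratio of the two sides lies in $[c,C]$. Integration over $I$ gives $e^{B(t)}\approx n(t):=1+\int_0^te^{B(s)}ds$. Hence $n'\approx n$, and
\begin{equation}\label{ker}
c\,e^{-C(t-s)}\le e^{B(s)-B(t)}\le C\,e^{-c(t-s)}\qquad(0\le s\le t).
\end{equation}
All constants here are independent of $I$.

From \eqref{thpt}, \eqref{rep} and \eqref{ker} we get
\[
v^*\le C(1+z),\qquad z(t):=\int_0^te^{-c(t-s)}\hat\sigma(s)\,v^*(s)\,ds .
\]
Thus $z'+cz\le C\hat\sigma(1+z)$. By \eqref{shat},
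\[
z(t)\le C\int_0^t\hat\sigma(s)\exp\Big(-c(t-s)+C\int_s^t\hat\sigma\Big)ds\le C\int_0^t\hat\sigma(s)e^{-c(t-s)/2}ds\le C .
\]
This proves the upper bound for $v$. The same formulas give
\[
v(x,t)\ge c\,e^{-Ct}+c\int_{(t-1)_+}^t\exp\big(-C\hat\sigma(s)^{1/2}\big)\,ds\ge c,
\]
where the last step uses \eqref{shat} and Jensen's inequality when $t\ge1$.

Finally, fix $t<T^*$. By \eqref{shat} and \eqref{thpt} if $t\ge1$, and by the assumption on $\theta_0$ if $t<1$, there is $s\in[(t-1)_+,t]$ with $\theta(\cdot,s)\ge c_0$. Here $c_0\in(0,\theta_*)$ does not depend on $t$. Moreover,
\[
c_v\theta_t-\kappa\Big(\frac{\theta_x}{v}\Big)_x=\frac{u_x^2-\theta u_x}{v}\ge-C_0\theta^2
\]
for some constant $C_0$. Let $c_v\beta'=-C_0\beta^2$ with $\beta(s)=c_0$. Testing the difference of these two relations with $(\beta-\theta)_+$ gives $\theta(\cdot,t)\ge\beta(t)\ge c$.
\end{proof}

With these bounds we have $\phi^2+\zeta^2/\theta\le C\min\{\eta,\Pi\}$. We also have
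\[
vA=\psi_x-\frac{\zeta U_x}{\Theta},\qquad \theta\ell_x=\zeta_x-\frac{\zeta\Theta_x}{\Theta},
\]
and $\ell_x^2\le C\theta_x^2/\theta^2+CU_x\Pi$ on $\cC$. Lemma \ref{ent} therefore shows that
\begin{equation}\label{D1}
D_1(t):=\int\Big(\frac{\psi_x^2}{\theta}+\frac{\zeta_x^2}{\theta^2}+U_x\Big(\phi^2+\frac{\zeta^2}{\theta}\Big)\Big)
\qquad\text{satisfies}\qquad\int_0^{T^*}D_1\,dt\le C .
\end{equation}
The powers of $\theta$ in \eqref{D1} are removed by an estimate for the total energy.

\begin{lemma}\label{L2}
For all $T<T^*$,
\[
\sup_{t\le T}\|(\phi,\psi,\zeta)\|^2+\int_0^T\!\!\int\big(\psi_x^2+\zeta_x^2+U_x(\phi^2+\zeta^2)\big)\le C .
\]
\end{lemma}

\begin{proof}
We use the total energy of the perturbation with the kinetic part counted twice,
\[
H=c_v\zeta+\psi^2 .
\]
By \eqref{cons} it satisfies
\begin{equation}\label{H}
H_t=(q+2G\psi)_x-G\psi_x+(G+P)U_x-2\psi U_t .
\end{equation}
On $\{H>1\}$ we have $1+\theta+\psi^2\le CH\le C\eta$. Consequently
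\[
\sup_x\big(H_+^{1/2}-1\big)_+\le C\int_{\{H>1\}}\Big(\frac{|\zeta_x|}{\theta}+\frac{|\psi_x|}{\sqrt\theta}\Big)H^{1/2}\le CD_1^{1/2}.
\]
Thus the set $\Omega=\Omega(t)=\{H>2\}$ satisfies
\begin{equation}\label{Om}
|\Omega|+\int_\Omega H\le C,\qquad H\le CD_1(t)\ \text{ on }\Omega .
\end{equation}

On $\Omega$ we have $G=\psi_x/v+O(H)$, $q=\kappa\zeta_x/v+O(1)$ and $H_x=c_v\zeta_x+2\psi\psi_x$. We multiply \eqref{H} by $(H-2)_+$ and use Young's inequality. This gives
\begin{equation}\label{H1}
\frac{d}{dt}\int(H-2)_+^2+c\int_\Omega\big(\zeta_x^2+(H-2)\psi_x^2\big)\le C\int_\Omega\big(\psi^2\psi_x^2+H^3\big).
\end{equation}
Let $k=2+c_v\sup\Theta$, so that $\{\psi^2>k\}\subset\Omega$. Multiplying $\psi_t=G_x-U_t$ by $(\psi^2-k)_+\psi$ gives the weighted velocity estimate
\begin{equation}\label{H2}
\frac{d}{dt}\int(\psi^2-k)_+^2+c\int_{\{\psi^2>k\}}\psi^2\psi_x^2\le C\int_\Omega H^3 .
\end{equation}
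On $\Omega\cap\{\psi^2\le k\}$ we have $\psi^2\psi_x^2\le\varepsilon(H-2)\psi_x^2+C_\varepsilon\psi_x^2/\theta$ for every $\varepsilon>0$, as one sees by treating large and bounded $H$ separately.

Add a large multiple $C_2$ of \eqref{H2} to \eqref{H1}, and put $X=\int(H-2)_+^2+C_2\int(\psi^2-k)_+^2$. Using \eqref{Om}, we arrive at
\[
X'+c\int_\Omega\big(\zeta_x^2+(H-2)\psi_x^2\big)\le CD_1(1+X).
\]
By \eqref{D1} and Gronwall's inequality, $X$ and the time integral of the second term are bounded. On $\{H\le3\}$ the temperature is bounded, so the required estimates there follow from $E\le C$ and \eqref{D1}. Lastly, $\int_\Omega U_x\zeta^2\le C\int_\Omega H^2\le CD_1$ by \eqref{Om}. The lemma is proved.
\end{proof}

It remains to estimate the first derivatives.

\begin{lemma}\label{grad}
For all $T<T^*$,
\[
\sup_{t\le T}\|(\phi_x,\psi_x,\zeta_x)\|^2+\int_0^T\big(\|\phi_x\|^2+\|\psi_{xx}\|^2+\|\zeta_{xx}\|^2\big)dt\le C .
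\]
\end{lemma}

\begin{proof}
Put $D_2=\|\psi_x\|^2+\|\zeta_x\|^2+\int U_x(\phi^2+\zeta^2)+\omega$. This function is integrable on $(0,T^*)$ by Lemmas \ref{profile} and \ref{L2}. Since $(p-P)_x=p(\ell_x-\lambda_x)+(p/P-1)P_x$, the momentum equation can be written as
\[
(\lambda_x-\psi)_t+p\lambda_x=f_0:=p\ell_x+\Big(\frac pP-1\Big)P_x+g-\Big(\frac{U_x}{V}\Big)_x .
\]
Here $\|f_0\|^2\le CD_2$. Also $\lambda_t=(\psi_x-\phi U_x/V)/v$, so $\|\lambda_t\|^2\le CD_2$. Multiplying by $\lambda_x$ and using $p\ge c$, we get
\[
\frac{d}{dt}\int\Big(\frac{\lambda_x^2}{2}-\psi\lambda_x\Big)+\int p\lambda_x^2=\int f_0\lambda_x+\int\psi_x\lambda_t\le\frac12\int p\lambda_x^2+CD_2 .
\]
As $\phi_x=v\lambda_x+\phi V_x/V$, it follows that $\|\phi_x\|\le C$ and that $D_3:=D_2+\|\phi_x\|^2$ is integrable on $(0,T^*)$.

Next, write
\[
\psi_t-\frac{\psi_{xx}}{v}=f_1:=-\frac{\psi_xv_x}{v^2}+\Big(\frac{U_x}{v}\Big)_x-(p-P)_x-g .
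\]
We have $|(p-P)_x|\le C\big(|\zeta_x|+\theta|\phi_x|+U_x(|\phi|+|\zeta|)\big)$. Sobolev's inequality and Lemma \ref{L2} give $\|\theta\|_{L^\infty}^2\le C(1+\|\zeta_x\|)$. Therefore
\[
\|f_1\|^2\le C\|\psi_x\|_{L^\infty}^2+CD_3\le C\|\psi_x\|\|\psi_{xx}\|+CD_3 .
\]
Multiplying by $-\psi_{xx}$, we obtain
\begin{equation}\label{px}
\frac{d}{dt}\|\psi_x\|^2+c\|\psi_{xx}\|^2\le CD_3 .
\end{equation}
In particular $\|\psi_x\|\le C$.

Finally,
\[
c_v\zeta_t-\frac{\kappa\zeta_{xx}}{v}=f_2:=-\frac{\kappa\zeta_xv_x}{v^2}+\kappa\Big(\frac{\Theta_x}{v}\Big)_x+\frac{u_x^2}{v}-p\psi_x-(p-P)U_x .
\]
Since $\int\psi_x^4\le C\|\psi_x\|^3\|\psi_{xx}\|$, the bounds already proved give
\[
\|f_2\|^2\le C\|\zeta_x\|\|\zeta_{xx}\|+C\|\psi_{xx}\|^2+CD_3 .
\]
Multiplying by $-\zeta_{xx}$, we obtain
\begin{equation}\label{zx}
\frac{d}{dt}\|\zeta_x\|^2+c\|\zeta_{xx}\|^2\le C\|\psi_{xx}\|^2+CD_3 .
\end{equation}
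Integrating \eqref{px} and \eqref{zx} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{point}, \ref{L2} and \ref{grad}, the $H^1$ norm of $(\phi,\psi,\zeta)$ is bounded on $[0,T^*)$, and $v,\theta\ge c$ there. If $T^*$ were finite, Lemma \ref{profile}(iv) and Lemma \ref{local} would extend the solution beyond $T^*$. Hence $T^*=\infty$. Uniqueness follows from Lemma \ref{local}, and \eqref{bounds} follows from the same three lemmas and Sobolev's inequality.

The function $y(t)=\|(\phi_x,\psi_x,\zeta_x)(t)\|^2$ is integrable on $(0,\infty)$. By \eqref{px}, \eqref{zx} and $\phi_{xt}=\psi_{xx}$, its derivative is bounded above by an integrable function. Hence $y(t)\to0$, and
\[
\|(\phi,\psi,\zeta)(t)\|_{L^\infty}^2\le C\|(\phi,\psi,\zeta)(t)\|\,y(t)^{1/2}\longrightarrow0 .
\]
Together with Lemma \ref{profile}(iv), this proves \eqref{conv}.
\end{proof}

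\section{Proof of Theorem \ref{half}}\label{s4}

Extend $v_0$ and $\theta_0$ to $\R$ as even functions, and $u_0$ as an odd function. Since $u_0(0)=0$, the extended data are of the class required in Theorem \ref{main}, with $(v_-,u_-,\theta_-)=(v_+,-u_+,\theta_+)$. We have
\[
\int_{v_+}^\infty a(s)\,ds=\frac{2\sqrt{\gamma\theta_+}}{\gamma-1}>u_+\ge0 .
\]
So there is $v_m\ge v_+$ with $u_+=\int_{v_+}^{v_m}a$, and \eqref{R} holds.

Let $(v,u,\theta)$ be the solution given by Theorem \ref{main}. The system is invariant under $(v,u,\theta)(x,t)\mapsto(v,-u,\theta)(-x,t)$. By uniqueness, $v$ and $\theta$ are even and $u$ is odd. Thus \eqref{wall} holds, and the restriction to $x>0$ has all the stated properties. Conversely, the same reflection extends any strong solution satisfying \eqref{wall} to a strong solution on $\R$. This proves uniqueness. \qed

\end{document}
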